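\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{fed}{\textbf{Definition}}[section]
\newtheorem{thm}[fed]{\textbf{Theorem}}
\newtheorem{lemma}[fed]{\textbf{Lemma}}
\newtheorem{rem}[fed]{\textbf{Remark}}
\newtheorem{prop}[fed]{\textbf{Proposition}}
\newtheorem{cor}[fed]{\textbf{Corollary}}

\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Two closed characteristics on hypersurfaces of class $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact star-shaped hypersurface of class $C^1$ in $\mathbb{R}^4$ carries at least two closed characteristics. This settles the multiplicity conjecture in dimension three in the $C^1$ class, as expected by \c{C}ineli, Ginzburg and G\"urel. If the number of closed characteristics is finite, two of them have incommensurable actions.

The same holds on any closed three-manifold for continuous contact forms with bounded exterior derivative. The Reeb vector field of such a form need not generate a flow.
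\end{abstract}

\maketitle

\section{Introduction}
Hamilton's equations make sense as soon as the Hamiltonian is continuously differentiable. In this generality Rabinowitz \cite{rabinowitz} proved that a compact star-shaped hypersurface in $\mathbb{R}^{2n}$ carries a closed characteristic. The multiplicity conjecture predicts at least $n$ of them. For convex hypersurfaces it is stated in Ekeland's book \cite[p.~198]{ekeland}, again in the class $C^1$.

The work on this conjecture uses more derivatives. For $n=2$ a second closed characteristic was found by Cristofaro-Gardiner and Hutchings \cite{cgh}, who treat smooth contact forms on all closed three-manifolds, and independently by Ginzburg, Hein, Hryniewicz and Macarini \cite{ghhm}. Liu and Long \cite{liu-long} gave a proof for hypersurfaces of class $C^3$. For arbitrary $n$, \c{C}ineli, Ginzburg and G\"urel \cite{cgg} proved the conjecture for smooth dynamically convex hypersurfaces. In the remark on smoothness in \cite[Section~1.1]{cgg} they note that their methods need two derivatives, and they raise the $C^1$ case. They expect the conjecture to remain true there for $n=2$, and they consider it possibly false for larger $n$. Multiplicity results can indeed be lost with regularity: the Arnold conjecture fails for Hamiltonian homeomorphisms \cite{bhs}.

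The purpose of this paper is to settle the case $n=2$. We work on a closed connected oriented three-manifold $Y$ with a \emph{rough contact form}. By this we mean a continuous one-form $\lambda$ such that $d\lambda$ is essentially bounded and $\lambda\wedge d\lambda$ is bounded below by a positive volume form. If $d\lambda$ is continuous, a characteristic is a solution of the ordinary differential equation of the Reeb vector field. In general we use solutions in the sense of Filippov, see Section~\ref{char}. A closed characteristic is \emph{simple} if it is embedded. We write
$$\vol(\lambda)=\int_Y\lambda\wedge d\lambda,$$
and we denote by $\mathcal{S}(\lambda)$ the set of all nonempty finite sums of periods of closed characteristics. The first result is a dichotomy.
\\ \\
\textbf{Theorem\,A:} \emph{For a rough contact form $\lambda$ at least one of the following holds.}
\begin{enumerate}
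\item \emph{There is $L>0$ such that every point of $Y$ lies on a simple closed characteristic of period at most $L$.}
\item \emph{We have
$$\liminf_{L\to\infty}\frac{\#\big(\mathcal{S}(\lambda)\cap[0,L]\big)}{L^2}\geq\frac{1}{2\vol(\lambda)}.$$}
\end{enumerate}
From it we obtain the multiplicity statement.
\\ \\
\textbf{Theorem\,B:} \emph{A rough contact form has at least two simple closed characteristics. If it has only finitely many, then the periods of two of them have irrational ratio. If it has exactly two, the product of their periods is at most $\vol(\lambda)$.}
\\ \\
Both theorems are proved in Section~\ref{gaps}. In Section~\ref{hyper} we apply them to $C^1$ hypersurfaces of contact type and deduce
\\ \\
\textbf{Theorem\,C:} \emph{A compact star-shaped hypersurface of class $C^1$ in $\mathbb{R}^4$ carries at least two geometrically distinct closed characteristics. If it carries only finitely many, two of them have incommensurable actions.}
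\\ \\
Irrational ellipsoids show that the number two is optimal.

One cannot simply pass to the limit in the smooth theorem, because the two orbits of an approximating contact form may converge to covers of the same curve. There is no linearized flow either, so the index theory of \cite{ghhm,liu-long,cgg} is not available. We pass to the limit in an inequality between spectral invariants instead.

The strategy of playing strict monotonicity of spectral invariants against their Weyl law is that of \cite{cgh}. For smooth forms, Cristofaro-Gardiner and Mazzucchelli \cite{cgm} showed that if all periods are multiples of one number, then every orbit is closed. We use the elementary spectral invariants of Hutchings \cite{hutchings}, together with his way of bounding a spectral gap by a ball in a perturbation, which refines the closing argument of Irie \cite{irie}. What has to be added is that the gap survives the limit. Its lower bound depends on a neighborhood free of almost closed orbits and on a symplectic ball over that neighborhood. In Sections~\ref{limit} and~\ref{balls} we control both using only bounds on $\lambda$ and $d\lambda$, with no bound on any derivative of the Reeb vector field.

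A smooth star-shaped hypersurface in $\mathbb{R}^4$ has either two or infinitely many closed characteristics \cite{cghhl}. We do not prove this stronger statement in the class $C^1$.

Finally, we mention two further classes of examples. Every contact form of class $C^1$ is a rough contact form. So is $f\lambda_0$ for a smooth contact form $\lambda_0$ and a positive Lipschitz function $f$. Thus Theorems A and B also cover star-shaped polytopes in $\mathbb{R}^4$ whose facets are transverse to the radial direction.

\section{Characteristics}\label{char}
Throughout, $Y$ is a smooth closed connected oriented three-manifold. We fix a Riemannian metric on $Y$ and denote its volume form by $\mu$.

\begin{fed}
A \emph{rough contact form} is a continuous one-form $\lambda$ on $Y$ whose distributional exterior derivative lies in $L^\infty$ and which satisfies
$$\lambda\wedge d\lambda\geq c\,\mu$$
almost everywhere for some constant $c>0$.
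\end{fed}

We fix such a form for the rest of the paper. Define essentially bounded vector fields $X$ and $R$ by
$$\iota_X\mu=d\lambda,\qquad R=\frac{X}{\lambda(X)}.$$
For every one-form $\alpha$ we have $\alpha\wedge d\lambda=\alpha(X)\mu$. In particular $\lambda(X)\geq c$ almost everywhere. Since $X$ is bounded and $\lambda$ is continuous, $\lambda$ has no zeros. We call $R$ the Reeb vector field.

For $y\in Y$ let $\mathcal{R}(y)$ be the set of all $v\in T_yY$ such that
\begin{equation}\label{fil}
\beta_y(v)\leq \operatorname*{ess\,lim\,sup}_{x\to y}\ \beta_x(R(x))
\end{equation}
for every continuous one-form $\beta$. This is Filippov's convexification of $R$, see \cite{filippov}. Every $v\in\mathcal{R}(y)$ satisfies
\begin{equation}\label{speed}
\lambda_y(v)=1,\qquad |v|\leq\|R\|_{L^\infty}.
\end{equation}

\begin{fed}
A \emph{closed characteristic} of period $T>0$ is a Lipschitz map $\gamma\colon\mathbb{R}/T\mathbb{Z}\to Y$ with
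$$\dot\gamma(t)\in\mathcal{R}(\gamma(t))$$
for almost every $t$. It is \emph{simple} if it is injective. Simple closed characteristics with the same image are identified.
\end{fed}

By \eqref{speed} the period equals $\int_\gamma\lambda$. Hence the period of a simple closed characteristic is determined by its image.

\begin{rem}\label{classical}
If $d\lambda$ is continuous, then $\mathcal{R}(y)=\{R(y)\}$. In this case the closed characteristics are the periodic $C^1$ solutions of $\dot\gamma=R(\gamma)$. Even then, different solutions may intersect.
\end{rem}

\begin{lemma}\label{short}
For every $\kappa>0$ there is $\tau_\kappa>0$ with the following property. If a Lipschitz map $\gamma\colon\mathbb{R}/T\mathbb{Z}\to Y$ satisfies $|\dot\gamma|\leq\kappa$ and $\lambda(\dot\gamma)\geq\frac12$ almost everywhere, then $T\geq\tau_\kappa$.
\end{lemma}
\begin{proof}
Because $\lambda$ is continuous, each point has an open neighborhood on which there is a smooth function $z$ with $|dz-\lambda|\leq\frac{1}{4\kappa}$. As long as $\gamma$ stays in this neighborhood, $z\circ\gamma$ has derivative at least $\frac14$. Therefore the loop $\gamma$ is not contained in any of these neighborhoods. Its length, which is at most $\kappa T$, is then bounded below by a Lebesgue number of this cover.
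\end{proof}

The next lemma replaces the fact that a periodic orbit of a flow covers an embedded one.

\begin{lemma}\label{decomp}
For a closed characteristic $\gamma$ there are finitely many simple closed characteristics, possibly with repetitions, whose union is the image of $\gamma$ and whose periods add up to the period of $\gamma$.
\end{lemma}
\begin{proof}
Suppose that $\gamma$ has period $T$ and is not simple. Then $\gamma(a)=\gamma(b)$ for some $a<b<a+T$. The restrictions of $\gamma$ to $[a,b]$ and $[b,a+T]$ define closed characteristics whose periods add up to $T$. We repeat this with every piece that is not simple. By \eqref{speed} and Lemma~\ref{short} all periods have a common positive lower bound, so the process stops.
\end{proof}

\section{Limits of closed orbits}\label{limit}
We first approximate $\lambda$ by smooth forms. If $d\lambda$ is discontinuous, their derivatives cannot converge uniformly. Property (iii) below is the substitute.

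\begin{lemma}\label{smooth}
There are smooth one-forms $\lambda_j$, $j\in\mathbb{N}$, with the following properties, where $\iota_{X_j}\mu=d\lambda_j$.
\begin{description}
\item[(i)] $\lambda_j$ converges uniformly to $\lambda$.
\item[(ii)] $d\lambda_j$ is uniformly bounded and converges to $d\lambda$ in $L^1$.
\item[(iii)] If $\alpha$ is a continuous one-form, $a\in\mathbb{R}$, and $\alpha(X)\geq a$ almost everywhere on an open set $U$, then for every compact $K\subset U$
$$\liminf_{j\to\infty}\ \min_K\alpha(X_j)\geq a.$$
\end{description}
\end{lemma}
\begin{proof}
Choose a finite smooth partition of unity $\rho_i$ subordinate to oriented charts. For a form with compact support in the $i$-th chart and large $j$, let $S_{ij}$ denote convolution of its coefficients with a nonnegative mollifier of radius $1/j$. Put
$$\lambda_j=\sum_i S_{ij}(\rho_i\lambda).$$
Then (i) holds. Convolution commutes with $d$, so
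$$d\lambda_j=\sum_iS_{ij}(\rho_i\,d\lambda)+\sum_iS_{ij}(d\rho_i\wedge\lambda).$$
The forms $d\rho_i\wedge\lambda$ are continuous and add up to zero. Hence the second sum tends to zero uniformly, and (ii) follows.

Since $\alpha$ is uniformly continuous and $d\lambda$ is bounded, the difference
$$\alpha\wedge S_{ij}(\rho_i\,d\lambda)-S_{ij}(\rho_i\,\alpha\wedge d\lambda)$$
tends to zero uniformly as well. For large $j$ we have on $K$
$$\sum_iS_{ij}(\rho_i\,\alpha\wedge d\lambda)\geq a\sum_iS_{ij}(\rho_i\mu),$$
and the right hand side converges uniformly to $a\mu$. This proves (iii).
\end{proof}

We fix such a sequence. Property (iii) with $\alpha=\lambda$ and $K=U=Y$ gives $\liminf_j\min_Y\lambda(X_j)\geq c$. In view of (i) and (ii), after discarding finitely many terms we may assume that
\begin{equation}\label{mixed}
\lambda_i(X_j)\geq\frac c2\qquad\text{for all }i,j.
\end{equation}
Consequently all the forms $(1-t)\lambda_i+t\lambda_j$ with $t\in[0,1]$ are contact forms, and their Reeb vector fields are bounded by a single constant $C$. We denote the Reeb vector field of $\lambda_j$ by
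$$R_j=\frac{X_j}{\lambda_j(X_j)}.$$
Properties (i) and (ii) also imply
\begin{equation}\label{volconv}
\lim_{j\to\infty}\vol(\lambda_j)=\vol(\lambda).
\end{equation}

\begin{prop}\label{compact}
Let $j_\nu\to\infty$, and let $\gamma_\nu\colon\mathbb{R}\to Y$ be $C^1$ curves with periods $T_\nu\in(0,L]$ such that
$$\lim_{\nu\to\infty}\ \sup_t\big|\dot\gamma_\nu(t)-R_{j_\nu}(\gamma_\nu(t))\big|=0.$$
Then along a subsequence $T_\nu$ converges to some $T\in(0,L]$, and $\gamma_\nu$ converges locally uniformly to a closed characteristic of $\lambda$ of period $T$.
\end{prop}
\begin{proof}
For large $\nu$ we have $|\dot\gamma_\nu|\leq C+1$, and $\lambda(\dot\gamma_\nu)$ converges uniformly to $1$. By Lemma~\ref{short} the periods are bounded away from zero. The Arzel\`a--Ascoli theorem provides a subsequence with $T_\nu\to T>0$ which converges locally uniformly to a $T$-periodic Lipschitz curve $\gamma$. In charts, the derivatives then converge in the weak-$*$ topology of $L^\infty$. Hence for every continuous one-form $\alpha$ and every bounded interval $I$
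\begin{equation}\label{weak}
\lim_{\nu\to\infty}\int_I\alpha(\dot\gamma_\nu)\,dt=\int_I\alpha(\dot\gamma)\,dt.
\end{equation}

Let $t_0$ be a point where $\gamma$ is differentiable. Put $y=\gamma(t_0)$ and $v=\dot\gamma(t_0)$. We show that $v\in\mathcal{R}(y)$. For every continuous one-form $\alpha$ we have
\begin{equation}\label{diff}
\alpha_y(v)=\lim_{h\searrow0}\frac1h\int_{t_0}^{t_0+h}\alpha(\dot\gamma)\,dt.
\end{equation}
Taking $\alpha=\lambda$ in \eqref{weak} and \eqref{diff} gives $\lambda_y(v)=1$.

Now let $\beta$ be a continuous one-form, and let $b$ be larger than the right hand side of \eqref{fil}. The form $\alpha=b\lambda-\beta$ satisfies $\alpha(X)\geq0$ almost everywhere on a neighborhood $U$ of $y$. Let $K\subset U$ be a compact neighborhood of $y$. Property (iii) and \eqref{mixed} give
$$\liminf_{j\to\infty}\ \min_K\alpha(R_j)\geq0.$$
If $h>0$ is small, then $\gamma_\nu([t_0,t_0+h])\subset K$ for all large $\nu$. By \eqref{weak} the integral of $\alpha(\dot\gamma)$ over $[t_0,t_0+h]$ is therefore nonnegative. From \eqref{diff} we obtain $\alpha_y(v)\geq0$, that is, $\beta_y(v)\leq b$. This proves \eqref{fil}.
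\end{proof}

\begin{cor}\label{free}
Suppose that $y\in Y$ lies on no closed characteristic of period at most $L$. Then there are an open neighborhood $U$ of $y$, a number $\delta>0$ and an index $j_0$ with the following property. For $j\geq j_0$, no periodic $C^1$ curve $\gamma$ of period at most $L$ with $|\dot\gamma-R_j(\gamma)|\leq\delta$ meets $U$.
\end{cor}
\begin{proof}
Otherwise there are curves $\gamma_\nu$ as in Proposition~\ref{compact} with $\gamma_\nu(0)\to y$. A subsequence converges to a closed characteristic through $y$ of period at most $L$.
\end{proof}

\section{Spectral invariants}\label{spec}
We recall the properties of Hutchings' elementary spectral invariants that we need. They are proved in \cite{hutchings}, see also the survey \cite{hutchings-survey}. The Weyl law relies on \cite{cghr}. We write
$$B(a)=\{w\in\mathbb{C}^2:\pi|w|^2\leq a\}.$$

\begin{thm}[Hutchings]\label{hut}
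To every smooth contact form $\alpha$ on $Y$ one can assign real numbers
$$0<c_1(\alpha)\leq c_2(\alpha)\leq\cdots,$$
which do not change if $\alpha$ is pulled back by a diffeomorphism, with the following properties.
\begin{description}
\item[Continuity] For $h\in C^\infty(Y)$ we have
$$e^{\min h}c_k(\alpha)\leq c_k(e^h\alpha)\leq e^{\max h}c_k(\alpha).$$
\item[Spectrality] $c_k(\alpha)\in\mathcal{S}(\alpha)$.
\item[Width bound] If $h\geq0$ is smooth and $B(a)$ embeds symplectically into
$$\big(\{(\sigma,y)\in\mathbb{R}\times Y:0<\sigma<h(y)\},\ d(e^\sigma\alpha)\big),$$
then $c_{k+1}(e^h\alpha)\geq c_k(\alpha)+a$.
\item[Weyl law] $\lim_{k\to\infty}c_k(\alpha)^2/k=2\vol(\alpha)$.
\end{description}
\end{thm}

We also use that for a smooth contact form $\alpha$ the set $\mathcal{S}(\alpha)$ has Lebesgue measure zero, see \cite[Lemma~2.2]{irie}. This follows from Sard's theorem, and we apply it only to the smooth forms $\lambda_j$.

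\begin{prop}\label{extend}
For every $k\geq1$ the limit
$$c_k(\lambda):=\lim_{j\to\infty}c_k(\lambda_j)$$
exists and belongs to $\mathcal{S}(\lambda)$. The sequence $c_k(\lambda)$ is nondecreasing, and
$$\lim_{k\to\infty}\frac{c_k(\lambda)^2}{k}=2\vol(\lambda).$$
\end{prop}
\begin{proof}
Consider the path of contact forms $\alpha_t=(1-t)\lambda_i+t\lambda_j$, with Reeb vector fields $R_{\alpha_t}$. The proof of Gray's theorem \cite[Theorem~2.2.2]{geiges} yields an isotopy $\phi_t$ and functions $h_t$ with
$$\phi_t^*\alpha_t=e^{h_t}\alpha_0,\qquad h_0=0,\qquad \partial_th_t=\big((\lambda_j-\lambda_i)(R_{\alpha_t})\big)\circ\phi_t.$$
Thus $|h_1|\leq C\|\lambda_i-\lambda_j\|_{C^0}$, and Theorem~\ref{hut} gives
$$\big|\log c_k(\lambda_i)-\log c_k(\lambda_j)\big|\leq C\|\lambda_i-\lambda_j\|_{C^0}.$$
It follows that the limit exists, is positive and is nondecreasing in $k$. Moreover
$$\big|\log c_k(\lambda)-\log c_k(\lambda_j)\big|\leq\delta_j:=C\|\lambda-\lambda_j\|_{C^0}.$$
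This bound does not depend on $k$. By the Weyl law for $\lambda_j$,
$$2e^{-2\delta_j}\vol(\lambda_j)\leq\liminf_{k\to\infty}\frac{c_k(\lambda)^2}{k}\leq\limsup_{k\to\infty}\frac{c_k(\lambda)^2}{k}\leq2e^{2\delta_j}\vol(\lambda_j).$$
Letting $j\to\infty$ and using \eqref{volconv} we get the Weyl law for $\lambda$.

It remains to show that $c_k(\lambda)\in\mathcal{S}(\lambda)$. Write $c_k(\lambda_j)$ as a sum of periods of closed orbits of $R_j$. By Lemma~\ref{short} the number of terms is bounded independently of $j$, so it is constant along a subsequence. We apply Proposition~\ref{compact} to each term in turn. This expresses $c_k(\lambda)$ as a sum of periods of closed characteristics of $\lambda$.
\end{proof}

\section{Balls in the symplectization}\label{balls}
To use the width bound in the limit we need balls whose size does not depend on $j$. Darboux's theorem gives no such control, because the contact structures $\ker\lambda_j$ converge only in the $C^0$ topology. We construct the balls from two flows, and we only need to bound their speed.

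\begin{prop}\label{ball}
Let $V\subset Y$ be open and nonempty, and let $s>0$. There is $\epsilon>0$ such that for all large $j$ the ball $B(\epsilon)$ embeds symplectically into
$$\big((0,s)\times V,\ d(e^\sigma\lambda_j)\big).$$
\end{prop}
\begin{proof}
Pick $y\in V$. Since $\lambda_y\neq0$, there are smooth oriented coordinates $(x_1,x_2,z)$ centered at $y$ with $dz=\lambda$ at $y$. Choose $r>0$ so small that the cube $Q=[-r,r]^3$ lies in $V$ and that for all large $j$
$$|dz-\lambda_j|\leq\frac{1}{2C}\quad\text{on }Q.$$
We only consider such $j$. By \eqref{mixed} we have on $Q$
\begin{equation}\label{trans}
dz(R_j)\geq\frac12,\qquad dz(X_j)\geq\frac c4.
\end{equation}
Consider the open discs
$$D=\{z=0,\ |x|<r/2\},\qquad D'=\{z=0,\ |x|<r/4\}.$$

Let $\phi_j^t$ be the flow of $R_j$. Since $|R_j|\leq C$, there is $\tau>0$, independent of $j$, such that $\phi_j^t(D)\subset Q$ for $t\in[0,\tau]$. Define
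$$\Phi_j\colon(0,\tau)\times D\to V,\qquad\Phi_j(t,x)=\phi^t_j(x).$$
By \eqref{trans} the vector field $R_j$ is transverse to $D$, and no orbit starting in $D$ returns to $D$ within time $\tau$. Hence $\Phi_j$ is an embedding. The Reeb flow preserves $\lambda_j$, so
$$\Phi_j^*\lambda_j=dt+\beta_j,\qquad\beta_j:=\lambda_j|_{TD}.$$

Write $\mu=g\,dx_1\wedge dx_2\wedge dz$ on $Q$. Then \eqref{trans} shows that
$$d\beta_j=g\,dz(X_j)\,dx_1\wedge dx_2\geq a\,dx_1\wedge dx_2,\qquad a:=\frac c4\min_Qg.$$
The forms $\beta_j$ are uniformly bounded. Therefore the vector fields $Z_j$ on $D$ defined by
$$\iota_{Z_j}d\beta_j=\beta_j$$
are uniformly bounded too. Consequently there is $s'\in(0,s]$, independent of $j$, such that the flow $\chi_j^\sigma$ of $Z_j$ is defined on $D'$ for $|\sigma|\leq s'$. We have $\beta_j(Z_j)=0$, so Cartan's formula gives $(\chi_j^\sigma)^*\beta_j=e^\sigma\beta_j$.

The map
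$$\Psi_j\colon(0,s')\times(0,\tau)\times D'\to(0,s)\times V,\qquad\Psi_j(\sigma,t,x)=\big(\sigma,\Phi_j(t,\chi_j^{-\sigma}(x))\big)$$
is an embedding. Using $\beta_j(Z_j)=0$ once more, we compute
$$\Psi_j^*(e^\sigma\lambda_j)=e^\sigma dt+e^\sigma(\chi_j^{-\sigma})^*\beta_j=e^\sigma dt+\beta_j.$$
Thus $\Psi_j$ is a symplectic embedding of the product of
$$\big((0,s')\times(0,\tau),\ e^\sigma d\sigma\wedge dt\big)\quad\text{and}\quad(D',d\beta_j).$$
The first factor has area $(e^{s'}-1)\tau$, and the second has area at least $a\pi r^2/16$. Both are diffeomorphic to an open disc. By Moser's theorem a closed round disc of smaller area embeds symplectically into each of them. Their product therefore contains a symplectic copy of $B(\epsilon)$ for
$$\epsilon=\frac12\min\Big\{(e^{s'}-1)\tau,\ \frac{a\pi r^2}{16}\Big\}.$$
This number does not depend on $j$.
\end{proof}

\section{Spectral gaps}\label{gaps}
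We now combine the last three sections.

\begin{thm}\label{gap}
Let $k\geq1$ and $L>c_{k+1}(\lambda)$. If some point of $Y$ lies on no closed characteristic of period at most $L$, then
$$c_k(\lambda)<c_{k+1}(\lambda).$$
\end{thm}
\begin{proof}
Let $y$ be such a point, and choose $U$, $\delta$ and $j_0$ by Corollary~\ref{free}. Take a smooth function $\psi\colon Y\to[0,1]$ with support in $U$ which equals $1$ on an open neighborhood $V$ of $y$. For $s\in[0,1]$ consider the smooth contact forms
$$\lambda_j^s=e^{s\psi}\lambda_j.$$
Define $W_j$ by $\iota_{W_j}\mu=d\psi\wedge\lambda_j$. Then $\lambda_j(W_j)=0$, and the Reeb vector field of $\lambda_j^s$ is
$$R_j^s=e^{-s\psi}\Big(R_j+s\,\frac{W_j}{\lambda_j(X_j)}\Big).$$
The fields $W_j$ are uniformly bounded. By \eqref{mixed} there is thus a constant $C'$, independent of $j$ and $s$, with $|R_j^s-R_j|\leq C's$. Fix $s_0\in(0,1]$ such that
$$C's_0\leq\delta,\qquad e^{s_0}c_{k+1}(\lambda)<L.$$
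After increasing $j_0$ we may assume that $e^{s_0}c_{k+1}(\lambda_j)\leq L$ for $j\geq j_0$.
\\ \\
\textbf{Claim:} \emph{For $j\geq j_0$ we have $c_{k+1}(\lambda_j^{s_0})=c_{k+1}(\lambda_j)$.}
\\ \\
Let $s\in[0,s_0]$. By the continuity property $c_{k+1}(\lambda_j^s)\leq L$. By spectrality this number is a sum of periods of closed orbits of $R_j^s$, each of period at most $L$. Corollary~\ref{free} shows that these orbits avoid $U$. Outside the support of $\psi$ the forms $\lambda_j^s$ and $\lambda_j$ agree, so the orbits are closed orbits of $R_j$ with the same periods. Hence the continuous function
$$[0,s_0]\to\mathbb{R},\qquad s\mapsto c_{k+1}(\lambda_j^s)$$
takes its values in $\mathcal{S}(\lambda_j)$. This set has measure zero, so the function is constant. The Claim is proved.
\\ \\
Let $\epsilon>0$ be given by Proposition~\ref{ball} for $V$ and $s_0$. The set $(0,s_0)\times V$ is contained in $\{0<\sigma<s_0\psi\}$. The width bound and the Claim therefore give
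$$c_{k+1}(\lambda_j)=c_{k+1}(\lambda_j^{s_0})\geq c_k(\lambda_j)+\epsilon$$
for all large $j$. Since $\epsilon$ does not depend on $j$, we conclude that $c_{k+1}(\lambda)\geq c_k(\lambda)+\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose first that $c_k(\lambda)=c_{k+1}(\lambda)$ for some $k$, and put $L=c_k(\lambda)+1$. By Theorem~\ref{gap} every point lies on a closed characteristic of period at most $L$. By Lemma~\ref{decomp} it lies on a simple one of period at most $L$. This is alternative (1).

Otherwise the numbers $c_k(\lambda)$ are pairwise distinct. By Proposition~\ref{extend} they belong to $\mathcal{S}(\lambda)$, and
$$\#\{k:c_k(\lambda)\leq L\}=\frac{L^2}{2\vol(\lambda)}+o(L^2).$$
This gives alternative (2).
\end{proof}

\begin{proof}[Proof of Theorem B]
We may assume that there are only finitely many simple closed characteristics. Let $T_1,\dots,T_m$ be their periods. A finite union of Lipschitz curves has measure zero in $Y$, so alternative (1) of Theorem A fails and alternative (2) holds. In particular $m\geq1$. By Lemma~\ref{decomp},
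$$\mathcal{S}(\lambda)\subset\{n_1T_1+\dots+n_mT_m:n_i\in\mathbb{Z},\ n_i\geq0\}.$$
If all ratios $T_i/T_1$ were rational, then $\mathcal{S}(\lambda)$ would lie in $T\mathbb{Z}$ for some $T>0$. It would then have at most $L/T$ elements in $[0,L]$, contradicting (2). Hence one of these ratios is irrational, and $m\geq2$.

If $m=2$, counting lattice points in a triangle gives
$$\#\big(\mathcal{S}(\lambda)\cap[0,L]\big)\leq\frac{L^2}{2T_1T_2}+O(L).$$
Comparison with (2) yields $T_1T_2\leq\vol(\lambda)$.
\end{proof}

\section{Hypersurfaces}\label{hyper}
Let $(M,\omega)$ be a symplectic four-manifold, and let $\Sigma\subset M$ be a closed connected hypersurface of class $C^1$. A \emph{closed characteristic of $\Sigma$} is an embedded $C^1$ circle in $\Sigma$ which is tangent to the line field $\ker\omega|_{T\Sigma}$. If $\Sigma$ is a regular level set of a $C^1$ Hamiltonian, such a circle is the image of a periodic solution of Hamilton's equations.

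We say that $\Sigma$ is of \emph{contact type} if near $\Sigma$ there is a one-form $\Lambda$ of class $C^1$ such that $d\Lambda=\omega$ and the restriction of $\Lambda\wedge\omega$ to $\Sigma$ has no zeros. The \emph{action} of a closed characteristic is the absolute value of the integral of $\Lambda$ over it.

\begin{thm}\label{contacttype}
A closed connected $C^1$ hypersurface of contact type in a symplectic four-manifold carries at least two closed characteristics. If it carries only finitely many, two of them have incommensurable actions.
\end{thm}
\begin{proof}
By Whitney's theorem a $C^1$ manifold has a compatible smooth structure. Thus $\Sigma$ is the image of a $C^1$ embedding $e\colon Y\to M$ of a smooth closed connected three-manifold. The form $\lambda=e^*\Lambda$ is continuous.

Choose smooth maps $e_\nu$ converging to $e$ in the $C^1$ topology. Then $e_\nu^*\Lambda\to\lambda$ and $d(e_\nu^*\Lambda)=e_\nu^*\omega\to e^*\omega$ uniformly. Hence
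$$d\lambda=e^*\omega$$
in the sense of distributions, and this form is continuous. The three-form $\lambda\wedge d\lambda$ is continuous and has no zeros. If we orient $Y$ by it, $\lambda$ is a rough contact form.

The Reeb vector field $R$ is continuous, and $de(R)$ spans $\ker\omega|_{T\Sigma}$. By Remark~\ref{classical} the map $e$ sends simple closed characteristics of $\lambda$ to closed characteristics of $\Sigma$. Conversely, a closed characteristic of $\Sigma$ can be parametrized so that $\Lambda$ takes the value $1$ on its velocity, and its preimage is then a simple closed characteristic of $\lambda$. Under this bijection periods correspond to actions. The assertion now follows from Theorem B.
\end{proof}

\begin{proof}[Proof of Theorem C]
A star-shaped hypersurface in $\mathbb{R}^4$ is a sphere transverse to the radial vector field. It is therefore of contact type with respect to
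$$\Lambda=\frac12\sum_{i=1}^2(x_i\,dy_i-y_i\,dx_i),$$
and Theorem~\ref{contacttype} applies.
\end{proof}

\end{document}
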